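\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newcommand{\CC}{\mathbb C}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathbb B}
\newcommand{\TT}{\mathbb T}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[On complex interpolation of Hardy spaces]{On complex interpolation of Hardy spaces in several variables: diagonals, lacunary series and type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Jones, the complex interpolation spaces between $H^p$ and $H^\infty$ on the unit disc are Hardy spaces. The analogue for the real method is known to hold on the ball and on the bidisc. We prove that the result for the complex method is false in every dimension $n\geq2$: it fails on the ball, on the polydisc and on every bounded domain with $C^2$ boundary, for all $1\leq p<\infty$ and all values of the interpolation parameter. When $p<2$, the interpolation space is not even isomorphic to the expected Hardy space. On the ball and on the polydisc, we show that it depends strictly on the endpoint $p$.
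\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega\subset\CC^n$ be either the polydisc $\DD^n$ or a bounded domain with $C^2$ boundary, such as the unit ball $\BB_n$. Let $\sigma$ be the normalized Haar measure of $\TT^n$ in the first case and the normalized surface measure of $\partial\Omega$ in the second. For $1\leq p<\infty$, boundary values identify the Hardy space $H^p=H^p(\Omega)$ with a closed subspace of $L^p(\sigma)$. The Bergman space $A^p=A^p(\Omega)$ consists of the holomorphic functions in $L^p(\Omega,dV)$, and $H^\infty$ is the space of bounded holomorphic functions.

Let $0<\theta<1$ and $q=p/(1-\theta)$. Since $[L^p,L^\infty]_\theta=L^q$, the complex interpolation space $[H^p,H^\infty]_\theta$ embeds continuously into $H^q$. The problem is to decide whether
\begin{equation}\label{eq:jones}
[H^p(\Omega),H^\infty(\Omega)]_\theta=H^q(\Omega).
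\end{equation}

For the unit disc, \eqref{eq:jones} is a celebrated theorem of Jones \cite{J83}, who also treated the real method; see \cite{Pi} for another approach. Jones proved moreover that $(H^1(\DD),H^\infty(\DD))$ is a Calder\'on couple \cite{J84}.

On the ball and on the polydisc, interpolation between two exponents in $(1,\infty)$ follows from the boundedness of the Szeg\H{o} projection, and the main difficulty is the endpoint $H^\infty$. For the real method it was overcome by Bourgain \cite{Bo} on the ball and by Kislyakov and Xu \cite{KX} on the bidisc; see also the survey \cite{Ki}. For the complex method, the problem has remained open on both domains, as far as we know.

Two negative results are close to it. Bayart and Masty{\l}o \cite{BM} showed that the Hardy spaces of the infinite-dimensional polydisc do not form an interpolation scale. Curc\u{a} \cite{Cu} gave a negative answer to the parallel question of Jones on the Sobolev spaces $W^{1,1}$ and $W^{1,\infty}$, by looking at traces. Our obstruction also lives on a trace.

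We prove that \eqref{eq:jones} is false whenever $n\geq2$, for every $\Omega$ as above, every $p\in[1,\infty)$ and every $\theta\in(0,1)$ (Theorems \ref{thm:ball} and \ref{thm:smooth}). No pseudoconvexity is assumed. For example,
\begin{equation}\label{eq:example}
\sum_{k\geq1}k^{-2/3}\,2^{k/2}\,z_1^{2^k}\ \in\ H^2(\BB_2)\setminus[H^1(\BB_2),H^\infty(\BB_2)]_{1/2}.
\end{equation}
On the ball and on the bidisc, the real and the complex halves of Jones's theorem therefore have opposite answers.

The method comes from the work of Bayart, Pellegrino and Rueda \cite[Section 2.3]{BPR} on injective tensor products. They reduce an analytic family of tensors to its diagonal by averaging over rotations with lacunary frequencies. They then average the diagonal coefficients, and apply the three-lines theorem to the single scalar function which remains. Here the diagonal is an analytic disc, and the diagonal coefficients are the lacunary Taylor coefficients along this disc. These coefficients carry very different weights in $H^p$, so they cannot be averaged directly. However, the complex method allows us to absorb the weights into the analytic family first.

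Section \ref{sec:general} turns this argument into a general criterion. By a type estimate, it also shows that for $p<2$ the two sides of \eqref{eq:jones} are not isomorphic as Banach spaces. In Section \ref{sec:ball} we apply the criterion to the ball and to the polydisc. We also show that, for fixed $q$, different values of $p$ give different spaces, and that $(H^1,H^\infty)$ is not a Calder\'on couple on the ball or on the bidisc. Section \ref{sec:smooth} deals with arbitrary $C^2$ domains, for both Hardy and Bergman spaces.

We end with some notation. The letters $C,c$ denote positive constants which may depend on $\Omega$ and on the exponents, but never on $k$ or $N$. We put $S=\{s\in\CC;\ 0\leq\re s\leq1\}$. For a Banach couple $(X_0,X_1)$, let $\mathcal F$ be the space of bounded continuous maps $\Phi:S\to X_0+X_1$, analytic in the interior, such that $t\mapsto\Phi(j+it)$ is bounded and continuous into $X_j$ for $j=0,1$. With $M_j(\Phi)=\sup_t\|\Phi(j+it)\|_{X_j}$, the norm of $[X_0,X_1]_\theta$ is (see \cite[Chapter 4]{BL})
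\begin{equation}\label{eq:norm}
\|F\|_{[\theta]}=\inf\big\{M_0(\Phi)^{1-\theta}M_1(\Phi)^\theta;\ \Phi\in\mathcal F,\ \Phi(\theta)=F\big\}.
\end{equation}

\section{Diagonal systems and complex interpolation}\label{sec:general}

In this section $(Z^p)_{1\leq p<\infty}$ is either the scale of Hardy spaces or the scale of Bergman spaces of $\Omega$, and $m$ is the corresponding finite measure, $\sigma$ or $V$. We isolate the structure on which all our proofs depend. Consider
\begin{itemize}
\item weights $\omega_k=\omega_0\lambda^k$, $k\geq1$, with $\omega_0>0$ and $0<\lambda<1$;
\item a measurable function $\rho\geq0$ with $m(\rho\leq t)\leq Ct$ for all $t>0$;
\item linear forms $\Lambda_k$ on $Z^1$;
\item functions $f_k$, holomorphic in $\Omega$ and continuous on $\overline\Omega$.
\end{itemize}
We call these data a {\it diagonal system} if the following three conditions hold.
\begin{enumerate}
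\item[(a)] For each $p\in[1,\infty)$, $\sum_k\omega_k|\Lambda_kF|^p\leq C\|F\|_p^p$ for all $F\in Z^p$.
\item[(b)] $\sum_k|\Lambda_kF|^2\leq C\|F\|_\infty^2$ for all $F\in H^\infty$.
\item[(c)] $|\Lambda_kf_k|\geq c$, and $|f_k|\leq C\min(1,\omega_k/\rho)^2$ $m$-almost everywhere.
\end{enumerate}

\begin{theorem}\label{thm:general}
Assume that $(Z^p)$ admits a diagonal system. Let $1\leq p<\infty$, $0<\theta<1$ and $q=p/(1-\theta)$.
\begin{enumerate}
\item[(i)] $[Z^p,H^\infty]_\theta$ is strictly contained in $Z^q$.
\item[(ii)] If $p<2$, then $[Z^p,H^\infty]_\theta$ is not isomorphic to a subspace of an $L^q$-space.
\end{enumerate}
\end{theorem}

Two lemmas are needed. The first is the averaging argument of \cite{BPR}, with the weights inserted in the analytic family.

\begin{lemma}\label{lem:lower}
For all $N\geq1$ and all $F\in[Z^p,H^\infty]_\theta$,
\[
\|F\|_{[\theta]}\geq cN^{\frac1q+\frac\theta2}\cdot\frac1N\sum_{k=1}^N\omega_k^{1/q}|\Lambda_kF|.
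\]
\end{lemma}

\begin{proof}
Let $\Phi\in\mathcal F$ satisfy $\Phi(\theta)=F$, and choose unimodular numbers $\eta_k$ with $\eta_k\Lambda_kF=|\Lambda_kF|$. By (a), each $\Lambda_k$ is continuous on $Z^p+H^\infty=Z^p$. Hence
\[
b(s)=\frac1N\sum_{k=1}^N\eta_k\,\omega_k^{(1-s)/p}\,\Lambda_k\Phi(s)
\]
is bounded and continuous on $S$, and analytic in the interior. Conditions (a) and (b) and H\"older's inequality give
\[
|b(it)|\leq CN^{-1/p}M_0(\Phi),\qquad |b(1+it)|\leq CN^{-1/2}M_1(\Phi).
\]
Since $(1-\theta)/p=1/q$, the three-lines theorem yields
\[
\frac1N\sum_{k=1}^N\omega_k^{1/q}|\Lambda_kF|=b(\theta)\leq CN^{-\frac1q-\frac\theta2}M_0(\Phi)^{1-\theta}M_1(\Phi)^\theta.
\]
We conclude by \eqref{eq:norm}.
\end{proof}

The second lemma says that the functions $\min(1,\omega_k/\rho)$ add up as if they had disjoint supports.

\begin{lemma}\label{lem:upper}
Let $1<r<\infty$. For all $N\geq1$,
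\[
\Big\|\sum_{k=1}^N\omega_k^{-1/r}\min(1,\omega_k/\rho)\Big\|_{L^r(m)}\leq CN^{1/r}.
\]
\end{lemma}

\begin{proof}
Call the sum $h$. Summing geometric series, we get $h\leq C\omega_N^{-1/r}$ and, where $\rho>0$,
\[
h\leq\sum_{\omega_k\geq\rho}\omega_k^{-1/r}+\frac1\rho\sum_{\omega_k<\rho}\omega_k^{1-1/r}\leq C\rho^{-1/r}.
\]
Consequently,
\begin{align*}
\int h^r\,dm&\leq C\int\min(\omega_N^{-1},\rho^{-1})\,dm=C\int_0^{1/\omega_N}m(\rho<1/u)\,du\\
&\leq C\big(1+\log^+(1/\omega_N)\big)\leq CN.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $\veps_1,\dots,\veps_N$ be independent uniform signs. Put $x_k=\omega_k^{-1/q}f_k$ and $F_\veps=\sum_{k=1}^N\veps_kx_k$. Averaging removes the off-diagonal terms:
\[
\omega_k^{1/q}\,\mathbb E|\Lambda_kF_\veps|\geq\omega_k^{1/q}\,\big|\mathbb E(\veps_k\Lambda_kF_\veps)\big|=|\Lambda_kf_k|\geq c.
\]
By Lemma \ref{lem:lower},
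\begin{equation}\label{eq:signs}
\mathbb E\|F_\veps\|_{[\theta]}\geq cN^{\frac1q+\frac\theta2}.
\end{equation}
On the other hand, (c) and Lemma \ref{lem:upper} show that $\|F_\veps\|_q\leq CN^{1/q}$ for every choice of signs. The two norms are thus not equivalent. As the inclusion $[Z^p,H^\infty]_\theta\subset Z^q$ is continuous, (i) follows from the open mapping theorem.

For (ii), condition (c) and the maximum principle give $\|f_k\|_\infty\leq C$, while
\[
\|f_k\|_p^p\leq C\int\min(1,\omega_k/\rho)^2\,dm=C\int_0^12u\,m(\rho<\omega_k/u)\,du\leq C\omega_k.
\]
Taking $\Phi$ constant in \eqref{eq:norm}, we obtain $\|x_k\|_{[\theta]}\leq C$. If $[Z^p,H^\infty]_\theta$ were isomorphic to a subspace of an $L^q$-space, it would have type $\min(2,q)$, and we would have $\mathbb E\|F_\veps\|_{[\theta]}\leq CN^{\max(1/2,1/q)}$. This contradicts \eqref{eq:signs}, because for $p<2$
\[
\frac1q+\frac\theta2=\frac{1-\theta}p+\frac\theta2>\max\Big(\frac12,\frac1q\Big).\qedhere
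\]
\end{proof}

\section{Hardy spaces of the ball and of the polydisc}\label{sec:ball}

In this section $n\geq2$ and $\Omega$ is $\BB_n$ or $\DD^n$.

\subsection{The failure of Jones's formula}

\begin{theorem}\label{thm:ball}
Let $1\leq p<\infty$, $0<\theta<1$ and $q=p/(1-\theta)$. Then
\[
[H^p(\Omega),H^\infty(\Omega)]_\theta\subsetneq H^q(\Omega),
\]
and for $p<2$ the two spaces are not isomorphic. Moreover, for every $N\geq1$ there is a polynomial $F$ of degree $2^N$ with $\|F\|_{[\theta]}\geq cN^{\theta/2}\|F\|_q$.
\end{theorem}

We use a restriction operator $R$ to a disc and an extension operator $E$ from this disc. For the ball, we set $\alpha=n-1$, $\rho(z)=(1-|z_1|^2)^{n-1}$ and
\[
RF(\zeta)=F(\zeta,0,\dots,0),\qquad Eg(z)=g(z_1).
\]
For the polydisc, we set $\alpha=1$, $\rho(z)=|z_1-z_2|$ and
\[
RF(\zeta)=F(\zeta,\zeta,0,\dots,0),\qquad Eg(z)=\int_0^1g\big(tz_1+(1-t)z_2\big)\,dt.
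\]
In both cases $REg=g$ and $\|Eg\|_\infty\leq\|g\|_\infty$. On the sphere, $z_1$ has density $\frac{n-1}\pi(1-|\zeta|^2)^{n-2}$ with respect to area measure on $\DD$ \cite[Section 1.4]{Ru}. It follows that $\sigma(\rho\leq t)\leq Ct$ for the ball, and this is clear for the polydisc.

Finally, let $\omega_k=2^{-k\alpha}$ and let $\Lambda_kF$ be the Taylor coefficient of order $2^k$ of $RF$.

\begin{lemma}\label{lem:RE}
The forms $\Lambda_k$ satisfy {\rm(a)} and {\rm(b)}. Moreover, if $g$ is a polynomial divisible by $\zeta^{2^{k-1}}$, then
\begin{equation}\label{eq:ext}
|Eg|\leq C\|g\|_\infty\min(1,\omega_k/\rho)\quad\text{on }\overline\Omega.
\end{equation}
\end{lemma}

\begin{proof}
Condition (b) follows from Parseval's identity for the bounded function $RF$. For (a), we start from the inequality
\begin{equation}\label{eq:trace}
\int_\DD|RF(\zeta)|^p(1-|\zeta|^2)^{\alpha-1}\,dA(\zeta)\leq C\|F\|_p^p,\qquad1\leq p<\infty.
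\end{equation}
On the ball, $F(z_1,0)$ is the average over $t$ of the functions $F(z_1,e^{it}z')$, so its $H^p$-norm is at most $\|F\|_p$. Together with the formula for the density of $z_1$, this gives \eqref{eq:trace}. On the bidisc, \eqref{eq:trace} is the boundedness of the diagonal restriction $H^p(\DD^2)\to A^p(\DD)$, proved by Horowitz and Oberlin \cite{HO}. The case of $\DD^n$ follows by averaging over rotations of $z_3,\dots,z_n$.

If $1-2^{-k}\leq r<1-2^{-k-1}$, then $r^{2^k}\geq1/4$, so that
\[
|\Lambda_kF|^p\leq4^p\int_0^{2\pi}|RF(re^{it})|^p\,\frac{dt}{2\pi}.
\]
The measure $r(1-r^2)^{\alpha-1}dr$ gives mass at least $c\,\omega_k$ to this interval. Integrating, summing over $k$ and using \eqref{eq:trace}, we get (a).

Let $d=2^{k-1}$. By Schwarz's lemma, $|g(\zeta)|\leq\|g\|_\infty|\zeta|^d$. On the ball, \eqref{eq:ext} follows from
\[
|z_1|^d\leq e^{-d(1-|z_1|^2)/2}\leq C\big(d(1-|z_1|^2)\big)^{-\alpha}.
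\]
On the polydisc, the primitive $G$ of $g$ vanishing at $0$ satisfies $\|G\|_\infty\leq\|g\|_\infty/d$. Since $Eg(z)=(G(z_1)-G(z_2))/(z_1-z_2)$ for $z_1\neq z_2$, we again obtain \eqref{eq:ext}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
Let $f_k=\big(E(\zeta^{2^{k-1}})\big)^2$, a homogeneous polynomial of degree $2^k$. We have $Rf_k=\zeta^{2^k}$, hence $\Lambda_jf_k=\delta_{jk}$, and \eqref{eq:ext} gives the bound required in (c). So we have a diagonal system, and Theorem \ref{thm:general} applies. For the last assertion, apply Lemmas \ref{lem:lower} and \ref{lem:upper} to $F=\sum_{k=1}^N\omega_k^{-1/q}f_k$.
\end{proof}

\begin{remark}
Let $\frac1q<\kappa<\frac1q+\frac\theta2$ and $F=\sum_kk^{-\kappa}\omega_k^{-1/q}f_k$. By Lemma \ref{lem:upper}, the terms with $2^j\leq k<2^{j+1}$ have a sum of norm at most $C2^{j(1/q-\kappa)}$ in $H^q$. Hence $F\in H^q$. Since $\frac1N\sum_{k\leq N}k^{-\kappa}\geq N^{-\kappa}$, Lemma \ref{lem:lower} shows that $F\notin[H^p,H^\infty]_\theta$. Example \eqref{eq:example} is a particular case.
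\end{remark}

\subsection{Dependence on the endpoint}

For $1\leq p<q<\infty$, write
\[
X_{p,q}=[H^p(\Omega),H^\infty(\Omega)]_{1-p/q}.
\]
In one variable this space is $H^q$, whatever $p$ is. In several variables we obtain a continuum of different spaces inside each $H^q$.

\begin{theorem}\label{thm:chain}
If $1\leq p_1<p_2<q<\infty$, then $X_{p_1,q}\subsetneq X_{p_2,q}\subsetneq H^q(\Omega)$.
\end{theorem}

The reason is that the exponent in Lemma \ref{lem:lower} is sharp. To see this we add an analytic parameter to Fournier's construction \cite{Fo} of bounded functions with prescribed lacunary coefficients.

\begin{lemma}\label{lem:fournier}
Let $1<p<q<\infty$ and $\theta=1-p/q$. For every $N\geq1$ there is a polynomial $G$ such that $\Lambda_kG=\omega_k^{-1/q}$ for $1\leq k\leq N$ and $\|G\|_{X_{p,q}}\leq CN^{\frac1q+\frac\theta2}$.
\end{lemma}

\begin{proof}
For $s\in S$, let $c_k=c_k(s)=\omega_k^{(s-1)/p}$, so that $|c_k|$ is nondecreasing in $k$. Define Laurent polynomials in $\zeta$ by $P_0=0$, $Q_0=1$ and, for $1\leq k\leq N$,
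\[
P_k=P_{k-1}+c_k\zeta^{2^k}Q_{k-1},\qquad Q_k=Q_{k-1}-\frac1N\,c_k^{-1}\zeta^{-2^k}P_{k-1}.
\]
By induction, the spectrum of $P_k$ lies in $[1,2^k]$, that of $Q_k$ lies in $(-2^k,0]$, and the constant term of $Q_k$ is $1$. Therefore
\begin{equation}\label{eq:blocks}
P_N=\sum_{k=1}^Nc_kg_k,\qquad g_k=\zeta^{2^k}Q_{k-1},
\end{equation}
where $g_k$ has its spectrum in $(2^{k-1},2^k]$ and leading coefficient $1$.

We apply the identity
\[
\Big|a-\frac bN\Big|^2+\frac{|a+b|^2}N=\Big(1+\frac1N\Big)\Big(|a|^2+\frac{|b|^2}N\Big)
\]
to $a=Q_{k-1}$ and $b=c_k^{-1}\zeta^{-2^k}P_{k-1}$. On $\TT$ it gives
\[
|Q_k|^2+\frac{|P_k|^2}{N|c_k|^2}=\Big(1+\frac1N\Big)\Big(|Q_{k-1}|^2+\frac{|P_{k-1}|^2}{N|c_k|^2}\Big).
\]
As $|c_k|$ is nondecreasing, an induction shows that
\begin{equation}\label{eq:energy}
|Q_k|^2+\frac{|P_k|^2}{N|c_k|^2}\leq\Big(1+\frac1N\Big)^k\leq e\quad\text{on }\TT,\quad1\leq k\leq N.
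\end{equation}

Let $\Phi(s)=EP_N$. This function is analytic and bounded on $S$, with values in a fixed finite-dimensional space of polynomials, so $\Phi\in\mathcal F$. If $\re s=1$, then $|c_N|=1$ and \eqref{eq:energy} gives $\|\Phi(s)\|_\infty\leq\sqrt{eN}$. If $\re s=0$, then $|c_k|=\omega_k^{-1/p}$ and $\|g_k\|_\infty\leq\sqrt e$. Hence \eqref{eq:blocks}, \eqref{eq:ext} and Lemma \ref{lem:upper} give $\|\Phi(s)\|_p\leq CN^{1/p}$. By \eqref{eq:norm}, $G=\Phi(\theta)$ satisfies the required bound. By \eqref{eq:blocks}, $\Lambda_kG=c_k(\theta)=\omega_k^{-1/q}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chain}]
Let $\theta_j=1-p_j/q$. The reiteration formula
\[
[[X_0,X_1]_a,X_1]_b=[X_0,X_1]_{1-(1-a)(1-b)}
\]
holds for every Banach couple and all $a,b\in(0,1)$; see \cite[Lemma 2]{CK}. It gives the continuous inclusion
\[
X_{p_1,q}=[X_{p_1,p_2},H^\infty]_{\theta_2}\subset[H^{p_2},H^\infty]_{\theta_2}=X_{p_2,q}.
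\]
Let $G$ be given by Lemma \ref{lem:fournier} for $p=p_2$. Applying Lemma \ref{lem:lower} with $p=p_1$, we find
\[
\|G\|_{X_{p_1,q}}\geq cN^{\frac1q+\frac{\theta_1}2}\geq cN^{\frac{\theta_1-\theta_2}2}\|G\|_{X_{p_2,q}}.
\]
Since $\theta_1>\theta_2$, the first inclusion of the theorem is strict by the open mapping theorem. The second one is strict by Theorem \ref{thm:ball}.
\end{proof}

\begin{question}
Is $\|F\|_{[\theta]}\leq C(\log d)^{\theta/2}\|F\|_q$ for every polynomial $F$ of degree $d\geq2$ on $\BB_n$?
\end{question}

\subsection{Calder\'on couples}

Let $K(t,F;X_0,X_1)$ be the infimum of $\|F_0\|_{X_0}+t\|F_1\|_{X_1}$ over all decompositions $F=F_0+F_1$. Recall that $(X_0,X_1)$ is a Calder\'on couple if, whenever $K(t,F)\leq K(t,G)$ for all $t>0$, some linear operator bounded on both $X_0$ and $X_1$ maps $G$ to $F$.

\begin{corollary}
If $\Omega=\BB_n$ with $n\geq2$, or if $\Omega=\DD^2$, then $(H^1(\Omega),H^\infty(\Omega))$ is not a Calder\'on couple.
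\end{corollary}

\begin{proof}
The theorems of Bourgain \cite{Bo} and of Kislyakov and Xu \cite{KX} state that, on these domains,
\[
K(t,F;H^1,H^\infty)\leq CK(t,F;L^1,L^\infty),\qquad F\in H^1,\ t>0.
\]
Take $F\in H^2\setminus[H^1,H^\infty]_{1/2}$. Let $g\in H^2(\DD)$ be an outer function whose modulus on $\TT$ has the same distribution as $1+|F|$. Let $\varphi$ be an inner function on $\Omega$ with $\varphi(0)=0$. We take $z_1$ on the bidisc, and such a function exists on the ball by \cite{Al}.

Composition with $\varphi$ is an isometry from $H^r(\DD)$ into $H^r(\Omega)$ for $1\leq r\leq\infty$, and it preserves boundary distributions. Since \eqref{eq:jones} holds on the disc, $G=g\circ\varphi$ belongs to $[H^1(\Omega),H^\infty(\Omega)]_{1/2}$. Furthermore,
\[
K(t,F;H^1,H^\infty)\leq CK(t,G;L^1,L^\infty)\leq K(t,CG;H^1,H^\infty).
\]
An operator bounded on $H^1$ and on $H^\infty$ preserves $[H^1,H^\infty]_{1/2}$, so it cannot map $CG$ to $F$.
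\end{proof}

\section{Hardy and Bergman spaces of smooth domains}\label{sec:smooth}

A general domain has no rotations. We replace Taylor coefficients by averages of derivatives along a complex line, and monomials by sums of peak functions.

\begin{theorem}\label{thm:smooth}
Let $\Omega\subset\CC^n$ be a bounded domain with $C^2$ boundary. Let $1\leq p<\infty$, $0<\theta<1$ and $q=p/(1-\theta)$.
\begin{enumerate}
\item[(i)] If $n\geq2$, then $[H^p(\Omega),H^\infty(\Omega)]_\theta\subsetneq H^q(\Omega)$.
\item[(ii)] For every $n\geq1$, $[A^p(\Omega),H^\infty(\Omega)]_\theta\subsetneq A^q(\Omega)$.
\end{enumerate}
In both cases the two spaces are not isomorphic if $p<2$.
\end{theorem}

We shall use the maximal theorem for Hardy spaces of $C^2$ domains \cite{St}: for every $B>1$ and $1\leq p<\infty$, the nontangential maximal function
\[
F^*(\xi)=\sup\big\{|F(z)|;\ z\in\Omega,\ |z-\xi|\leq B\operatorname{dist}(z,\partial\Omega)\big\}
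\]
satisfies $\|F^*\|_{L^p(\sigma)}\leq C\|F\|_{H^p}$.

\subsection{Support functions along a boundary curve}

Write $z=(z_1,z')$, the variable $z'$ being absent if $n=1$. Choose a boundary point of maximal norm. After a translation and a unitary change of variables, this point is $0$ and
\[
\overline\Omega\subset\{z;\ \im z_1\geq c|z|^2\}.
\]
Near $0$, the domain is $\{v>0\}$, where $v(z)=\im z_1-h(\re z_1,z')$ and $h$ is a $C^2$ function with $h(0)=0$ and $\nabla h(0)=0$. By the above inclusion, the real Hessian of $h$ at $0$ is positive definite. For small real $x$, set
\begin{gather*}
\gamma(x)=(x+ih(x,0),0),\qquad b_j(x)=2\frac{\partial v}{\partial z_j}(\gamma(x)),\\
\ell_x(z)=\sum_{j=1}^nb_j(x)\big(z_j-\gamma_j(x)\big),\qquad\beta(x)=ib_1(x)=1-i\,\partial_xh(x,0).
\end{gather*}
We also put $M=2n+2$.

\begin{lemma}\label{lem:geometry}
There exist an open ball $W$ centered at $0$, in which $\Omega$ coincides with $\{v>0\}$, and $a>0$ such that, for $|x|\leq a$, we have $\gamma(x)\in W$ and
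\begin{align}
&c|z'|^2\leq\re\ell_x(z)-v(z)\leq C|z-\gamma(x)|^2\quad\text{for }z\in W,\label{eq:g1}\\
&\partial_x\im\ell_x(z)\geq\tfrac12\quad\text{for }z\in W,\label{eq:g2}\\
&\re\ell_x(z)\geq c\quad\text{for }z\in\overline\Omega\setminus W,\label{eq:g3}\\
&|\beta(x)|\leq2,\qquad\re\big(\beta(x)(1+\beta(x))^{-M-1}\big)\geq2^{-M-2}.\label{eq:g4}
\end{align}
\end{lemma}

\begin{proof}
The function $\re\ell_x$ is the linearization of $v$ at $\gamma(x)$. Hence $\re\ell_x(z)-v(z)$ is the remainder in the first order Taylor expansion of $h$ at $(x,0)$. As the Hessian of $h$ is positive definite near $0$, \eqref{eq:g1} holds for small $x$ and $z$.

The functions $b_j$ are of class $C^1$, so $\partial_x\ell_x(z)$ is continuous in $(x,z)$. Its value at $(0,0)$ is $-b_1(0)\gamma_1'(0)=i$. This gives \eqref{eq:g2} for small $x$ and $z$, and we fix $W$ accordingly.

Finally, $\re\ell_0(z)=\im z_1\geq c|z|^2$ on $\overline\Omega$, and $\beta(0)=1$. By continuity and compactness, the remaining properties hold if $a$ is small enough.
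\end{proof}

\subsection{A diagonal system}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
By Theorem \ref{thm:general}, it is enough to construct a diagonal system. Let $\alpha=n-1$ and $m=\sigma$ in case (i), and $\alpha=n$ and $m=V$ in case (ii). Fix $L\geq16$ so large that
\begin{equation}\label{eq:L}
2\sum_{j\neq0}(|j|L/4)^{-M-1}\leq2^{-M-3}.
\end{equation}
Let $\delta_0\in(0,a/L)$ be small, and put
\[
\delta_k=4^{-k}\delta_0,\qquad\omega_k=\delta_k^\alpha,\qquad J_k=L\delta_k\mathbb Z\cap[-a,a].
\]
Then $c\leq\delta_k\,\#J_k\leq C$. For $x\in J_k$, let $w_{k,x}=\gamma_1(x)+i\delta_k$. For small $\delta_0$, the points $(w_{k,x},0)$ lie in $\Omega\cap W$. Define
\[
\Lambda_kF=\frac1{\#J_k}\sum_{x\in J_k}i\delta_k\frac{\partial F}{\partial z_1}(w_{k,x},0),\qquad f_k=\sum_{x\in J_k}\Big(1+\frac{\ell_x}{\delta_k}\Big)^{-M}.
\]
Let $\tau=v+|z'|^2$ on $\overline\Omega\cap W$ and $\tau=1$ on $\overline\Omega\setminus W$, and set $\rho=\tau^\alpha$. In the coordinates $(\re z_1,v,z')$ we see that $m(\tau\leq t)\leq Ct^\alpha$, that is, $m(\rho\leq t)\leq Ct$.

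We record a consequence of \eqref{eq:g2}:
\begin{equation}\label{eq:sep}
|\im\ell_x(z)-\im\ell_y(z)|\geq\tfrac12|x-y|\qquad(z\in W,\ x,y\in J_k).
\end{equation}
When $k$ is fixed we write $\delta$ for $\delta_k$.

\smallskip
{\it Condition} (c). By \eqref{eq:g1} and \eqref{eq:g3}, $\re\ell_x\geq c\tau\geq0$ on $\overline\Omega$. In particular, $f_k$ is holomorphic near $\overline\Omega$. Moreover,
\[
\sum_{x\in J_k}|1+\ell_x(z)/\delta|^{-2}\leq C\qquad(z\in\overline\Omega).
\]
Indeed, for $z\in W$ the numbers $\im\ell_x(z)/\delta$ are $L/2$-separated by \eqref{eq:sep}. For $z\notin W$, each of the $O(1/\delta)$ terms is $O(\delta^2)$ by \eqref{eq:g3}. Since $M-2=2n\geq2\alpha$, we obtain
\[
|f_k|\leq C(1+c\tau/\delta)^{-2n}\leq C\min(1,\omega_k/\rho)^2.
\]

Next, let $x\in J_k$ and $z=(w_{k,x},0)$. We have
\[
i\delta\frac{\partial f_k}{\partial z_1}(z)=-M\sum_{y\in J_k}\beta(y)\Big(1+\frac{\ell_y(z)}\delta\Big)^{-M-1}.
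\]
Since $\ell_x(z)=\beta(x)\delta$, the term $y=x$ of the sum has real part at least $2^{-M-2}$, by \eqref{eq:g4}. If $y=x+jL\delta$ with $j\neq0$, then \eqref{eq:sep} gives
\[
|\im\ell_y(z)|/\delta\geq|j|L/2-2\geq|j|L/4.
\]
By \eqref{eq:L}, these terms contribute at most $2^{-M-3}$ in modulus. Averaging over $x$, we get $\re\Lambda_kf_k\leq-M2^{-M-3}$.

\smallskip
For the other two conditions we need a neighborhood of each $(w_{k,x},0)$. Let $D_{k,x}\subset\CC$ be the disc of center $w_{k,x}$ and radius $\delta/8$, and let $\eta>0$ be small. For $w\in D_{k,x}$ and $u=(u_2,\dots,u_n)$ with $|u|\leq\eta\sqrt\delta$, put
\[
\Psi_x(w,u)=\Big(w-\frac1{b_1(x)}\sum_{j=2}^nb_j(x)u_j,\ u\Big).
\]
This linear map preserves volume. At $z=\Psi_x(w,u)$ we have
\[
\ell_x(z)=\beta(x)\delta+b_1(x)(w-w_{k,x}),\qquad|z-\gamma(x)|^2\leq C(\delta^2+\eta^2\delta).
\]
Recall that $\re\beta=1$ and $1\leq|b_1|=|\beta|\leq2$. Thus $\re\ell_x(z)\in[3\delta/4,5\delta/4]$. By \eqref{eq:g1}, if $\eta$ and $\delta_0$ are small enough, all these points $z$ lie in a fixed compact subset of $W$ and satisfy
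\begin{equation}\label{eq:height}
\delta_k/2<v(z)<2\delta_k,\qquad|\ell_x(z)|\leq3\delta_k.
\end{equation}
The first estimate separates different values of $k$. The second one, together with \eqref{eq:sep} and $L\geq16$, separates different $x\in J_k$. Hence the sets of points $\Psi_x(w,u)$ attached to distinct pairs $(k,x)$ are disjoint. In particular, the discs $D_{k,x}$ are pairwise disjoint.

For $F$ holomorphic in $\Omega$, let $g(w)=F(w,0)$ and $v_0(w)=v(w,0)$.

\smallskip
{\it Condition} (b). Let $\chi\geq0$ be a smooth function with compact support in $\{w;\ (w,0)\in W\}$ and equal to $1$ on all the discs $D_{k,x}$. For $\epsilon>0$, apply Green's formula on $\{v_0>\epsilon\}$ to $|g|^2$ and to the $C^2$ function $\psi=\chi\cdot(v_0-\epsilon)$, which vanishes on the boundary. With $\nu$ the outer normal, this gives
\begin{align*}
4\int_{\{v_0>\epsilon\}}\psi|g'|^2\,dA&=\int_{\{v_0>\epsilon\}}|g|^2\Delta\psi\,dA-\int_{\{v_0=\epsilon\}}|g|^2\,\partial_\nu\psi\,ds\\
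&\leq C\|F\|_\infty^2,
\end{align*}
uniformly for small $\epsilon$. By the Cauchy--Schwarz inequality, the subharmonicity of $|g'|^2$ and \eqref{eq:height},
\[
|\Lambda_kF|^2\leq C\delta_k^3\sum_{x\in J_k}|g'(w_{k,x})|^2\leq C\sum_{x\in J_k}\int_{D_{k,x}}v_0|g'|^2\,dA.
\]
We sum over $k$ and let $\epsilon\to0$ in the previous estimate to get (b).

\smallskip
{\it Condition} (a). Let $T_{k,x}$ be the image under $\Psi_x$ of
\[
D_{k,x}\times\big\{u\in\CC^{n-1};\ \tfrac12\eta\sqrt{\delta_k}<|u|<\eta\sqrt{\delta_k}\big\},
\]
with $T_{k,x}=D_{k,x}$ if $n=1$, and let $T_k=\bigcup_{x\in J_k}T_{k,x}$. We use Cauchy's estimate in $w$, and then the sub-mean value inequality for $|F\circ\Psi_x|^p$ on spheres in the variable $u$. This yields
\[
|\delta_kg'(w_{k,x})|^p\leq C\delta_k^{-2}\int_{D_{k,x}}|g|^p\,dA\leq C\delta_k^{-n-1}\int_{T_{k,x}}|F|^p\,dV.
\]
Averaging over $x\in J_k$ and using disjointness, we find
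\begin{equation}\label{eq:local}
\delta_k^n|\Lambda_kF|^p\leq C\int_{T_k}|F|^p\,dV.
\end{equation}
The sets $T_k$ are pairwise disjoint, so this proves (a) in case (ii).

In case (i), write a point $z\in T_k$ as $z=\xi+(it,0)$, where $t=v(z)<2\delta_k$. For small $\delta_0$, the point $\xi$ belongs to
\[
\Sigma_k=\big\{\xi\in\partial\Omega\cap W;\ \tfrac12\eta\sqrt{\delta_k}<|\xi'|<\eta\sqrt{\delta_k}\big\}.
\]
Since $v$ is Lipschitz, $\operatorname{dist}(z,\partial\Omega)\geq ct$. Therefore $|F(z)|\leq F^*(\xi)$ for a suitable fixed aperture $B$. Integrating first in $t$, we deduce from \eqref{eq:local} that
\[
\delta_k^{n-1}|\Lambda_kF|^p\leq C\int_{\Sigma_k}(F^*)^p\,d\sigma.
\]
Since $\sqrt{\delta_{k+1}}=\frac12\sqrt{\delta_k}$, the sets $\Sigma_k$ are pairwise disjoint; it is here that we need $n\geq2$. Summing over $k$ and applying the maximal theorem, we obtain (a).
\end{proof}

\end{document}
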